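# Serrin's problem on arbitrary epigraphs: rigidity up to dimension eight and a planar counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berestycki, Caffarelli and Nirenberg asked whether an epigraph carrying a bounded solution of Serrin's overdetermined problem must be a half-space. Del Pino, Pacard and Wei gave counterexamples in dimensions $N\ge9$. We prove that for $N\le8$ the answer is yes for every nonlinearity of the Allen–Cahn type considered by Berestycki, Caffarelli and Nirenberg. We assume nothing about the graph at infinity and no monotonicity or stability of the solution. For nonzero Neumann data the result holds for any Lipschitz nonlinearity $f$ under the necessary condition $f(\sup u)\le0$. We also show that for unrestricted Lipschitz $f$ and zero Neumann data the answer is no in every dimension $N\ge2$.

## 1. Introduction

Let $N\ge2$ and $\Omega=\{x_N>\varphi(x')\}$, with $\varphi\in C^{2,\alpha}_{loc}(\mathbb R^{N-1})$. Write $\Gamma=\partial\Omega$, and let $\nu$ be the inner unit normal. For $f$ locally Lipschitz on $[0,\infty)$ and a constant $c\ge0$, we consider bounded classical solutions of
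$$\Delta u+f(u)=0,\quad u>0\ \text{ in }\Omega,\qquad u=0,\quad \partial_\nu u=c\ \text{ on }\Gamma. \tag{1}$$
By Schauder theory, $u$ is $C^2$ up to $\Gamma$.

Berestycki, Caffarelli and Nirenberg [BCN] studied nonlinearities such that, for some $\mu>0$,
$$f>0\text{ on }(0,\mu),\qquad f\le0\text{ on }[\mu,\infty),\qquad \liminf_{s\downarrow0}f(s)/s>0, \tag{A}$$
and which are also nonincreasing just below $\mu$. Examples are $u-u^3$ and $u-u^2$. They proved that $\Omega$ is a half-space if $\varphi$ is globally Lipschitz and asymptotically flat. Their general conjecture predicts the same conclusion for every smooth epigraph and every Lipschitz $f$.

The best previous results are the following.

* Farina and Valdinoci [FV] removed asymptotic flatness for $N\le3$.
* Del Pino, Pacard and Wei [DPW] constructed counterexamples for $N\ge9$, in particular for $f(u)=u-u^3$. By analogy with Bernstein's problem, they suggested a positive answer in low dimensions.
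* Wang and Wei [WW] treated a subclass of (A) with $f'(\mu)<0$. They proved rigidity if $N=2$, if $\varphi$ is globally Lipschitz, or if $N\le8$ **and $\partial_Nu>0$**. They asked whether monotonicity can be removed.
* For the same subclass, Beuvin and Farina [BF] proved rigidity of monotone solutions when $\varphi$ has one-sided linear growth. They removed monotonicity when $\varphi$ is bounded below and its translates satisfy a compactness condition. For $N\le3$ and $\varphi$ bounded below they also treat more general $f$.
* Ros, Ruiz and Sicbaldi [RRS] proved rigidity for every $f$ when $N=2$ and $c>0$.

**Theorem 1.** *Let $u$ be a bounded solution of (1) with $c>0$ and $f(\sup u)\le0$. Assume one of the following:*

1. *$N\le8$;*
2. *$N$ is arbitrary, and $\varphi$ or $-\varphi$ is bounded above by $C(1+|x'|)$.*

*Then $\Omega$ is a half-space and $u$ is a function of the distance to $\Gamma$.*

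The condition $f(\sup u)\le0$ is necessary for the conclusion. Indeed, a bounded positive one-dimensional solution is increasing, so it converges to a zero of $f$. In the main cases of interest the condition is automatic.

**Corollary 2.** *Assume 1 or 2, and let $u$ be a bounded solution of (1). Then $\Omega$ is a half-space and $u$ is one-dimensional in each of these cases:*

*(a) $f$ satisfies (A), and $c$ is arbitrary;*

*(b) $u\le\mu$, $f(\mu)=0$, and $\int_0^sf<c^2/2$ for all $s\in[0,\mu)$.*

Together with [DPW], part (a) settles the epigraph question for the class (A): rigidity holds exactly when $N\le8$. Part (b) covers bistable, ignition and degenerate monostable nonlinearities when $c>0$ is the slope of the planar profile joining $0$ to $\mu$.

Without hypotheses on $f$ and $c$, the conjecture fails for epigraphs already in the plane.

**Theorem 3.** *For every $N\ge2$, problem (1) with $f(u)=u-1$ and $c=0$ has a solution with $0<u<2$ in $\Omega=\{x_N>-x_1^2/2\}$.*

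In particular, the hypothesis $c\neq0$ in [RRS] cannot be dropped. We do not decide whether solutions with $c>0$ and $f(\sup u)>0$ exist for $3\le N\le8$.

**Method.** In Lipschitz epigraphs, the sliding method of [BCN] gives uniqueness and monotonicity together. In general epigraphs, uniqueness for the Dirichlet problem fails even within the class (A) [J]. We therefore do not try to prove that $u$ is monotone or minimizes an energy. We work with $\Gamma$ itself.

Modica's inequality makes the complement of $\Omega$ mean convex, which gives sharp upper bounds for the area of $\Gamma$. Where a large ball in $\Omega$ touches $\Gamma$, we prove an approximate opposite curvature inequality and a lower area bound. These facts imply that blow-downs minimize perimeter (§4), and that flatness at infinity forces $\Gamma$ to be a hyperplane (§5).

Several ideas come from earlier work. Sliding radial barriers is used in [BCN]. Modica's inequality [Mo] was applied to overdetermined problems in [WW, RSW], and our proof of it uses the two-point method of [AX]. Counting contact points on both sides of an interface is Savin's idea [S]. Using flatness at all larger scales follows [CRS].

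## 2. Barriers and mean convexity

In §§2–5 we assume $c>0$ and $f(M)\le0$, where $M=\sup u$. Translate so that $0\in\Gamma$, and put
$$n=N-1,\qquad K=\mathbb R^N\setminus\Omega,\qquad \rho=\operatorname{dist}(\cdot,K),\qquad W(s)=\frac{c^2}2-\int_0^sf .$$
Extend $u$ by zero to $K$. Constants may depend on $N,f,c,M$.

Any compact set lies in $K$ after a large downward translation, and in $\Omega$ after a large upward one. The function $\rho$ is nondecreasing in $x_N$. It follows that each set $\{\rho>R\}$ is path connected.

We use the following standard combination of Harnack's inequality and Hopf's barrier.

**(H)** *Let $v\ge0$ be $C^2$ in $B_1(a)$ and $C^1$ on its closure, with $|\Delta v|\le Lv+\eta$. If $v(p)=0$ for some $p\in\partial B_1(a)$, then $v\le C(N,L)(|\nabla v(p)|+\eta)$ in $B_{1/2}(a)$.*

**Lemma 4.** *The function $u$ is Lipschitz on $\mathbb R^N$, and $u(x_k+\cdot)\to M$ locally uniformly for some points $x_k$.*

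*Proof.* If $0<r=\rho(x)\le1$, apply (H) to $u(x+r\,\cdot)/r$. This gives $u\le Cr$ on $B_{r/2}(x)$. Interior estimates now bound $\nabla u$.

If $u(x_k)\to M$, a subsequence of $u(x_k+\cdot)$ converges to a function $U\le M$ with $U(0)=M$. In $\{U>0\}$ we have $\Delta(M-U)=f(U)\le C(M-U)$. By the strong maximum principle, $\{U=M\}$ is open as well as closed. ∎

**Lemma 5.** *Suppose $s>0$ and $W>0$ on $[0,s]$. There is $C_s$ such that for each $x\in\Omega$ some point $y$ satisfies*
$$u(y)\ge s,\qquad |y'-x'|\le C_s,\qquad y_N\le x_N+C_s .$$
*In particular, $W$ has a zero in $(0,M]$. This lemma does not require $f(M)\le0$.*

*Proof.* For small $\eta>0$, the solution of
$$g'=\sqrt{2(W(g)-\eta(1+g))},\qquad g(0)=0,$$
reaches $s$ at a finite time $L$. It satisfies $g'(0)<c$ and $g''+f(g)=-\eta$. Choose $R$ with $n\max g'<\eta R$. Put $a_\tau=(x',\tau)$ and
$$\Psi_\tau(y)=g\big((|y-a_\tau|-R)_+\big)\quad\text{on }\overline B_{R+L}(a_\tau).$$
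Then $\Delta\Psi_\tau+f(\Psi_\tau)<0$ where $\Psi_\tau>0$.

Suppose $u<s$ on all these balls with $\tau\le x_N$. There is a least $\tau\le x_N$ such that $u\ge\Psi_\tau$ at some $y\in\overline\Omega\cap\overline B_{R+L}(a_\tau)$. The point $y$ lies in the open ball, and there $\Psi_\tau$ touches $u$ from above in $\overline\Omega$. If $y\in\Omega$, this contradicts the strict differential inequality. If $y\in\Gamma$, it gives $c\le g'(0)$, also a contradiction. So $C_s=R+L$ works.

If $W>0$ on $[0,M]$, we could take $s>M$, which is absurd. ∎

**Lemma 6.** *We have $\min_{[0,M]}W=0$. Let $\theta$ be the first zero of $W$. For large $R$ there are $\eta_R\in(0,R^{-3/2})$ and $g_R:[0,R]\to[0,\theta)$ with $g_R(0)=0$ and*
$$\tfrac12(g_R')^2=W(g_R)-\eta_R-\frac{2n}R\int_{g_R}^\theta\sqrt{2W},\qquad g_R'\ge0, \tag{2}$$
*such that*
$$u(x)\ge\psi_a(x):=g_R(R-|x-a|)\quad\text{whenever }x\in B_R(a)\subset\Omega. \tag{3}$$

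*Proof.* Let $m=\min_{[0,M]}W$, so $m\le0$ by Lemma 5. For now let $\theta>0$ be the first point where $W=m$, and set
$$V=W-m,\qquad A(s)=V(s)-\frac{2n}R\int_s^\theta\sqrt{2V}.$$
For $R$ large and $0<\eta<R^{-3/2}$, let $s_\eta\in(0,\theta)$ be the first point where $A=\eta$. Put $L_\eta=\int_0^{s_\eta}(2(A-\eta))^{-1/2}ds$. By Fubini's theorem,
$$\int_0^{R^{-3/2}}L_\eta\,d\eta\le\theta\sqrt{2R^{-3/2}}.$$
Hence some $\eta=\eta_R$ has $L_\eta\le\sqrt2\,\theta R^{3/4}<R/2$.

Let $g_R$ be the increasing solution of $g'=\sqrt{2(A(g)-\eta)}$, $g(0)=0$, on $[0,L_\eta]$, continued by the constant $s_\eta$. It is $C^{1,1}$. On $(0,L_\eta)$,
$$g_R''+f(g_R)=\frac{2n}R\sqrt{2V(g_R)}\ge\frac{2n}Rg_R'.$$
Also $A'(s_\eta)\le0$, so $f(s_\eta)\ge0$. Therefore $\Delta\psi_a+f(\psi_a)\ge0$ a.e. in $B_R(a)$.

Consider the centers $a\in\{\rho>R\}$ for which $\psi_a<u$ on $\overline B_R(a)$. This set is open. It is nonempty by Lemma 4, and relatively closed by the strong maximum principle. So it is all of $\{\rho>R\}$. If $\rho(a)=R$, approximate $a$ from above. This proves (3).

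Finally, take $a$ with $\rho(a)=R$ and compare normal derivatives at a nearest point of $\Gamma$. We get $c\ge g_R'(0)$, and $g_R'(0)\to\sqrt{c^2-2m}$ as $R\to\infty$. Hence $m=0$. ∎

**Lemma 7.** *We have $\theta=M$. The solution of $w'=\sqrt{2W(w)}$, $w(0)=0$, is an increasing bijection $[0,\infty)\to[0,M)$, and $u=w(d)$ for a $1$-Lipschitz function $d$ on $\mathbb R^N$. In particular $d\le\rho$.*

*Proof.* For $\eta>0$ solve $e'(s)=\eta(M-s)\sqrt{2(W+e)}$, $e(0)=\eta$, on $[0,M]$. Then $e>0$, and $e\to0$ uniformly as $\eta\to0$. Set $G(s)=\int_0^s(2(W+e))^{-1/2}$ and $D=G(u)$. In $\Omega$,
$$\Delta D=G'(u)(W'+e')(u)\,(1-|\nabla D|^2)-\eta(M-u). \tag{4}$$

Suppose $D$ is not $1$-Lipschitz. Then there is $\sigma>0$ such that, for all small $\gamma>0$, the function
$$D(y)-D(x)-|x-y|-\gamma\sqrt{1+|x|^2}$$
has a maximum of at least $\sigma$, attained at some $(x,y)$. Clearly $x\ne y$ and $y\in\Omega$.

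If $x\in K$, moving $x$ towards $y$ increases $D(x)$ at rate at most $cG'(0)<1$. For small $\gamma$ this contradicts maximality. So $x\in\Omega$, and
$$|\nabla D(y)|=1,\qquad|\nabla D(x)|=1+O(\gamma).$$
Translating $x$ and $y$ together gives $\Delta D(y)-\Delta D(x)\le N\gamma$. By (4), $u(y)-u(x)\le C_\eta\gamma$. As $\gamma\to0$, this contradicts $D(y)-D(x)\ge\sigma$.

Letting $\eta\to0$, we obtain
$$\Big|\int_{u(x)}^{u(y)}(2W)^{-1/2}\Big|\le|x-y|.$$
Now $W'(\theta)=0$. This is clear if $\theta<M$, and follows from $f(M)\le0$ if $\theta=M$. Thus $W(s)\le C(\theta-s)^2$, and the integral diverges at $\theta$. Taking $x\in K$ gives $u<\theta$, and the lemma follows. ∎

With $b=w''/w'$, the function $d$ satisfies
$$\Delta d=b(d)(1-|\nabla d|^2)\quad\text{in }\overline\Omega. \tag{5}$$
On $\Gamma$ we have $\nabla d=\nu$, so $\Delta d=0$ there. Also $d_{\nu\nu}\le0$, because $|\nabla d|\le1$. Hence $K$ is mean convex:
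$$\operatorname{div}_\Gamma\nu=\Delta d-d_{\nu\nu}\ge0. \tag{6}$$

The unit vector field $X(x)=\nu(x',\varphi(x'))$ therefore has $\operatorname{div}X\ge0$. Let $D$ be a bounded Lipschitz open set. Let $F\subset D$ be a set of finite perimeter, possibly empty, at positive distance from $K$. Integrating $\operatorname{div}X$ over $(D\cap\Omega)\setminus F$ gives
$$\mathcal H^n(\Gamma\cap D)\le\operatorname{Per}(F;D)+\int_{\partial D}|\chi_{\overline\Omega}-\chi_F|\,d\mathcal H^n, \tag{7}$$
where $\chi_F$ on $\partial D$ denotes the trace. In particular,
$$\mathcal H^n(\Gamma\cap B_r(x))\le Cr^n\ \text{ for all }x,\qquad |\Omega\cap B_r(x)|\ge r^N/C\ \text{ for }x\in\overline\Omega. \tag{8}$$
For the second bound, (7) and the isoperimetric inequality show that $v(r)=|\Omega\cap B_r(x)|$ satisfies $v^{n/N}\le Cv'$ a.e.

## 3. Contact with large balls

Put
$$I(t)=\int_t^\infty(w')^2=\int_{w(t)}^M\sqrt{2W},\qquad \Theta(T)=3n\int_0^T\frac I{(w')^2}.$$
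For fixed $T>0$, equation (2) gives, uniformly on $[0,T]$ as $R\to\infty$,
$$(w^{-1}\circ g_R)'=1-\frac1R\Big(\frac{2nI}{(w')^2}+o(1)\Big).$$
So by (3), for $R$ large depending on $T$,
$$d(x)\ge t-\Theta(T)/R\qquad\text{if }B_R(a)\subset\Omega\text{ and }t=R-|x-a|\in[0,T]. \tag{9}$$

The next lemma is an approximate reverse of (6). We will apply it to the signed distance from a test surface.

**Lemma 8.** *For each $\delta>0$ there are $\ell$ and $R_1$ with the following property. If $R\ge R_1$ and $p\in\Gamma$, there is no $t\in C^2(B_\ell(p))$ with $t(p)=0$ such that, throughout $B_\ell(p)$,*
$$|\nabla t|=1,\quad |D^2t|\le\frac1{\delta R},\quad \Delta t\ge\frac\delta R,\quad B_R\big(x+(R-t(x))\nabla t(x)\big)\subset\Omega .$$

*Proof.* Define $h$ by
$$h(0)=0,\qquad (w')^2h'=\frac\delta2\Big(I-\frac{I(0)}2\Big).$$
Then $h'(0)>0$ and $h''+2bh'=-\delta/2$. Since $I(t)\to0$ and $w'$ is bounded, $h(T)+\Theta(T)\to-\infty$ as $T\to\infty$. Fix $T$ with $h(T)+\Theta(T)<0$. Let $\gamma=\delta/(8n)$, choose $r$ with $\gamma r^2>\max_{[0,T]}h+\Theta(T)$, and put $\ell=r+T+2$.

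Suppose $t$ exists. Use coordinates with $p=0$ and $\nabla t(0)=e_N$. Then $t=x_N+O(1/R)$ in $C^1(B_\ell)$. For large $R$, the set
$$U=\{x\in B_\ell:0<t<T,\ |x'|<r\}\subset\Omega$$
is relatively compact in $B_\ell$, and (9) holds on $\overline U$. Define
$$Z=t+\frac{h(t)-\gamma|x'|^2}R .$$
Then $Z\le d$ on $\partial U$. This follows from $d\ge0$ where $t=0$, and from (9) elsewhere.

Suppose $Z-d$ has a positive maximum in $U$. At that point $\nabla d=\nabla Z$, and $d=t+O(1/R)$ by (9). Using (5),
$$0\ge\Delta Z-b(d)(1-|\nabla Z|^2)\ge\frac{\delta+h''+2bh'-2n\gamma+o(1)}R=\frac{\delta/4+o(1)}R .$$
This is impossible for large $R$, so $Z\le d$ in $U$. But then, for small $s>0$,
$$d(se_N)\ge(1+h'(0)/R)s+o(s)>s,$$
contradicting Lemma 7. ∎

**Lemma 9.** *There is $R_2\ge1$ with the following property. Let $R\ge R_2$ and $0<r<1$. Let $A\subset\{\rho=R\}$ be bounded, and let $Y\subset\Gamma$ be the set of nearest points in $K$ to points of $A$. Then $A$ can be covered by at most*
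$$C(r)\,\mathcal H^n\big(\Gamma\cap\{\operatorname{dist}(\cdot,Y)<r\}\big)$$
*unit balls.*

*Proof.* We may assume $r$ is small.

*Each contact point carries area.* Let $p\in Y$, and let $\bar u(s)$ be the mean of $u$ over $\partial B_s(p)$. By (3), $\bar u(r)\ge c_1r$. Since $u$ is Lipschitz, $\bar u(\varepsilon r)\le c_1r/2$ for a fixed $\varepsilon>0$. As distributions,
$$\Delta u=c\,\mathcal H^n|_\Gamma-f(u)\chi_\Omega.$$
Therefore
$$\frac{c_1r}2\le\int_{\varepsilon r}^r\frac{\Delta u(B_s(p))}{\mathcal H^n(\partial B_s)}\,ds\le Cr^{1-n}\mathcal H^n(\Gamma\cap B_r(p))+Cr^2 .$$
For small $r$ this gives
$$\mathcal H^n(\Gamma\cap B_r(p))\ge c_2r^n. \tag{10}$$

*Nearby contacts with nearby normals have nearby centers.* Let $a=p+R\nu(p)\in A$, with nearest point $p$. By (2), $|\Delta\psi_a+f(\psi_a)|\le C/R$ on $B_1(p+\nu(p))$, and $|c-g_R'(0)|\le C/R$. Applying (H) to $u-\psi_a$ gives
$$0\le u-\psi_a\le C/R\quad\text{on }B_{1/2}(p+\nu(p)).$$

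Let $(\tilde a,\tilde p)$ be another such pair, with $|p-\tilde p|+|\nu(p)-\nu(\tilde p)|\le1/4$. Then $|\psi_a-\psi_{\tilde a}|\le C/R$ on $B_{1/4}(p+\nu(p))$. Since $g_R'$ is bounded below on $[0,2]$, the function $|x-a|-|x-\tilde a|$ is $O(1/R)$ on this ball. Its Hessian is also $O(1/R)$, so its gradient at the center is $O(1/R)$. Thus, seen from the center, the points $a,\tilde a$ have distances and directions that differ by $O(1/R)$. Hence $|a-\tilde a|\le C$.

Now take a maximal $2r$-separated subset of $Y$. Its cardinality is controlled by (10). Cover the unit sphere by finitely many sets of diameter $1/8$, and assume $r\le1/32$. Each point of the separated set, together with each set of normals, accounts for a subset of $A$ of diameter at most $C$. ∎

**Lemma 10.** *For $R_2\le t\le S$ we have $|\{0<\rho<t\}\cap B_S|\le CtS^n$.*

*Proof.* Fix a constant $C'$. By Lemma 9 and (8), the set $\{\rho=R\}\cap B_{C'S}$ is covered by $CS^n$ unit balls whenever $R_2\le R\le S$.

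A point with $R\le\rho<R+1$ lies within distance $1$ of $\{\rho=R\}$. If $0<\rho(x)<R_2$, apply Lemma 5 with $s=w(R_2)$. The resulting point $y$ has $\rho(y)\ge d(y)\ge R_2$. The inequality $\rho(y)\ge R_2$ persists when $y$ is raised to height $x_N+C_s$. So $x$ lies within a fixed distance of $\{\rho=R_2\}$.

Summing over $R=R_2,R_2+1,\dots$ up to $t$ proves the claim. ∎

## 4. The blow-down

We use these standard facts on sets of finite perimeter [G, Ma].

* Local minimizers of $\operatorname{Per}(F)+\delta|F|$ satisfy volume density estimates on both sides, uniformly for $0\le\delta\le1$. Their boundary is smooth near any point touched by an exterior ball, with mean curvature $-\delta$. Our convention is that balls have positive mean curvature.
* A nontrivial perimeter minimizer in $\mathbb R^N$ has a nontrivial minimizing tangent cone at infinity. If that cone is a half-space, so is the set.
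* Nontrivial minimizing cones in $\mathbb R^m$, $m\le7$, are half-spaces (Simons).

We also use the following splitting result [GMM, Lemma 2.3], as in [BF]. A nontrivial minimizing cone $\mathcal C$ with $\mathcal C+e_N\subset\mathcal C$ is a half-space or a cylinder $\mathcal C'\times\mathbb R$ over a minimizing cone.

Let $\omega(S)$ be the least $\omega\ge0$ such that, for some unit vector $e$,
$$B_S\cap\{x\cdot e>\omega\}\subset\Omega,\qquad B_S\cap\{x\cdot e<-\omega\}\subset K .$$

**Proposition 11.** *Under assumption 1 or 2 of Theorem 1, $\omega(S)=o(S)$ as $S\to\infty$.*

*Proof.* Let $S_k\to\infty$, $\Omega_k=\Omega/S_k$ and $K_k=K/S_k$. It suffices to prove the claim along a subsequence. We may assume $K_k\to K^*$ locally in Hausdorff distance. Put $O=\mathbb R^N\setminus K^*$.

Compact subsets of $O$ eventually lie in $\Omega_k$. Lemma 10 gives $|\Omega_k\cap K^*\cap B_j|\to0$ for each $j$. Hence $\chi_{\Omega_k}\to\chi_O$ in $L^1_{loc}$. By (8), $O$ is nonempty and has locally finite perimeter. Also $O+\tau e_N\subset O$ for $\tau>0$.

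**Step 1.** *Let $K'$ be a local Hausdorff limit of translates $K_k'$ of $K_k$. No open set $F$ disjoint from $K'$ has smooth boundary with negative mean curvature near a point $p\in K'\cap\partial F$.*

Otherwise, write $F$ near $p$ as the region above a graph, in suitable coordinates. Add a small positive quadratic to the graph, so that the contact at $p$ is strict and the mean curvature is still negative. Maximize the height above this graph over the part of $K_k'$ in a small closed ball around $p$. This yields translates of $F$, by $o(1)$, that touch $K_k'$ at points $p_k\to p$ and miss $K_k'$ in that ball.

Near $p_k$ these translates have interior tangent balls of a fixed small radius $\eta$ that miss $K_k'$. After dilation by $S_k$, their signed distance functions contradict Lemma 8 with $R=\eta S_k$.

**Step 2: comparison sets.** Fix any center. For almost every radius, the ball $B$ has three properties: $\mathcal H^n(\partial B\cap\partial\Omega_k)=0$ for all $k$; the trace of $\chi_O$ on $\partial B$ is its restriction; and $\chi_{\Omega_k}\to\chi_O$ in $L^1(\partial B)$ along a subsequence.

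Put $O_\delta=\{\operatorname{dist}(\cdot,K^*)>\delta\}$. For $F\subset B$ and $\delta\ge0$, define
$$J_\delta(F)=\operatorname{Per}(F;B)+\int_{\partial B}|\chi_F-\chi_{O_\delta}|\,d\mathcal H^n+\delta|F| .$$
Then $J_\delta\to J_0$ uniformly as $\delta\to0$. For $\delta>0$ let $F_\delta$ minimize $J_\delta$, and let $A\subset\overline B$ be the support of $\chi_{F_\delta}$.

We have $A\cap\partial B\subset\overline{O_\delta}$. Indeed, around any other point of $\partial B$, a hyperplane cuts off a small cap of $\overline B$ that misses $\overline{O_\delta}$. Removing this cap from $F_\delta$ does not increase the sum of the first two terms, because intersection with a half-space does not increase perimeter. It strictly decreases the third term unless $F_\delta$ is null in the cap.

We claim that
$$\operatorname{dist}(A,K_k)\ge\delta/2\quad\text{for all large }k. \tag{11}$$
Suppose not. Since $K_k$ is a subgraph, along a subsequence there are $\tau_k\ge0$ with $\operatorname{dist}(A,K_k-\tau_ke_N)=\delta/2$. A subsequential limit $K'$ of these translates satisfies $K'\subset K^*$ and $\operatorname{dist}(A,K')=\delta/2$.

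Let $q\in A$ and $p\in K'$ realize this distance. Since $A\cap\partial B\subset\overline{O_\delta}$, we have $q\in B$. The ball $B_{\delta/2}(p)$ touches $F_\delta$ from outside at $q$. So $\partial F_\delta$ is smooth near $q$, with mean curvature $-\delta$. Translating the interior of $F_\delta$ near $q$ by $p-q$ contradicts Step 1. This proves (11).

**Step 3: minimality.** By (11), we may apply (7) to $\Omega_k$ with $F=F_\delta$. Letting $k\to\infty$ gives $\operatorname{Per}(O;B)\le J_0(F_\delta)$. Letting $\delta\to0$ gives $\operatorname{Per}(O;B)\le\inf J_0$. Thus $O$ minimizes perimeter in $\mathbb R^N$.

Moreover,
$$\text{if }O\text{ has full measure near }x,\text{ then }x\in O. \tag{12}$$
To see this, take a small ball $B$ centered at $x$. Then $\inf J_0=0$, so $\operatorname{Per}(B\setminus F_\delta)=J_0(F_\delta)\to0$. Hence $|B\setminus F_\delta|\to0$. The density estimates give $x\in A$ for small $\delta$, and $A\subset O$ by (11).

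Since $0\in K^*$, (12) shows that $O$ does not have full measure.

**Step 4: classification.** A tangent cone $\mathcal C$ of $O$ at infinity satisfies $\mathcal C+e_N\subset\mathcal C$. So it is a half-space or a nontrivial cylinder $\mathcal C'\times\mathbb R$.

If $N\le8$, the cylinder is itself a half-space. Under assumption 2, either $\mathcal C$ contains an open cone around $e_N$ or it misses one around $-e_N$. No nontrivial vertical cylinder does so.

In both cases $O=\{x\cdot e>\alpha\}$ up to a null set. By (12), $K^*\subset\{x\cdot e\le\alpha\}$. By the volume bound in (8), $\overline{\Omega_k}\cap B_1\subset\{x\cdot e\ge\alpha-o(1)\}$. Since $0\in\Gamma$, we get $\alpha=0$. Hence $\omega(S_k)=o(S_k)$. ∎

## 5. Flatness at infinity implies rigidity

**Proposition 12.** *In any dimension, if $\omega(S)=o(S)$, then $\Omega$ is a half-space.*

*Proof.* Suppose not. Then the nondecreasing function $\omega$ is eventually at least some $\omega_0>0$. Choose $r_k\ge k$ such that
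$$\varepsilon_k:=\frac{\omega(r_k)}{r_k}\ge\frac12\sup_{r\ge k}\frac{\omega(r)}r .$$
Then $\varepsilon_k\to0$ and $\omega(r)\le2\varepsilon_kr$ for $r\ge r_k$. For large $k$ we have $\omega_k:=\omega(r_k)\ge\omega_0$.

**Step 1: rescaling.** For each $k$, rotate so that an optimal normal at radius $r_k$ is $e_N$. We use only (6), (7) and Lemmas 8 and 9, which are invariant under rotations. Put
$$y=x'/r_k,\qquad z=x_N/\omega_k .$$

For $r_k\le r\le r'\le2r$, optimal normals at radii $r$ and $r'$ differ by at most $C\varepsilon_k$. Summing over dyadic scales shows that $x\in\Omega$ whenever
$$x_N>C\varepsilon_k(r_k+|x|)\log(2+|x|/r_k),$$
and symmetrically for $K$. Since $\varepsilon_k\log(1/\varepsilon_k)\to0$, it follows that in the ball $\mathcal B_k=\{|x|<4r_k/\varepsilon_k\}$,
$$\{z>\Phi(y)\}\subset\Omega,\qquad\{z<-\Phi(y)\}\subset K,\qquad\Phi(y):=C_1(1+|y|^{3/2}). \tag{13}$$

In the coordinates $(y,z)$, a subsequence of $\Gamma\cap\mathcal B_k$ converges locally in Hausdorff distance to a closed set $\Sigma\ni0$. Each vertical line meets $\Sigma$. Let $v^+(y)$ and $v^-(y)$ be the greatest and least heights of $\Sigma$ over $y$. Then $v^+$ is upper semicontinuous, $v^-$ is lower semicontinuous, and $|v^\pm|\le\Phi$.

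For a fixed $\Lambda\ge1$ we will use Euclidean balls of radius
$$R_k=\frac{r_k^2}{\Lambda\omega_k}=\frac{r_k}{\Lambda\varepsilon_k}\to\infty .$$
Such a ball lies in $\mathcal B_k$ for large $k$ if its boundary passes through a point with bounded $(y,z)$. Its lower hemisphere is a graph $z=\beta(y)$ with $D^2\beta\ge\Lambda\,\mathrm{Id}$. If the lowest point is $(y_0,z_0)$, this graph converges locally uniformly to $z_0+\Lambda|y-y_0|^2/2$.

**Step 2: $v^+$ is subharmonic and $v^-$ is superharmonic.** Suppose a quadratic polynomial $P$ with $\Delta P<0$ touches $v^+$ strictly from above at $y_0$, within $\overline B_\eta(y_0)$. Then graphs $z=P(y)+o(1)$ touch $K$ from above, in this cylinder intersected with $\mathcal B_k$, at points $p_k$ whose $y$-coordinates tend to $y_0$.

Take $\Lambda$ large, and consider the balls of radius $R_k$ tangent from above to these graphs near $p_k$. They lie above the graphs for $|y-y_0|\le\eta$, and above $z=\Phi(y)$ elsewhere. So they lie in $\Omega$.

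In the original variables, the signed distance $t$ to the graph satisfies
$$|D^2t|\le\frac C{R_k},\qquad\Delta t=\frac{-\Delta P+o(1)}{\Lambda R_k}$$
on every ball $B_\ell(p_k)$ of fixed radius. This contradicts Lemma 8.

Similarly, suppose a polynomial with $\Delta P>0$ touches $v^-$ strictly from below. Then $K$ is touched from inside by a region of negative mean curvature, contradicting (6).

**Step 3: $v^+=v^-$ almost everywhere.** Otherwise there are numbers $\alpha<\alpha'$ and a compact set $E\subset\mathbb R^n$ of positive measure such that
$$v^-\le\alpha<\alpha'\le v^+\quad\text{on }E.$$
Put $r=\min\{1/2,(\alpha'-\alpha)\omega_0/4\}$. Let $a_0=(C(r)|B_1^n|)^{-1}$, with $C(r)$ from Lemma 9. Choose a smooth bounded open set $Q\supset E$ with $|Q|<(1+a_0)|E|$.

Let $D_k=\{y\in Q,\ |z|<C_2\}$, with $C_2$ a large constant. Its bottom lies in the interior of $K$, and its side has area $O(\varepsilon_kr_k^n)$. By (7),
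$$\mathcal H^n(\Gamma\cap D_k)\le(|Q|+o(1))\,r_k^n. \tag{14}$$

*Contacts from above.* For each $y_0\in E$, place a ball of radius $R_k$ with vertical axis $y=y_0$. By (13), it lies in $\Omega$ when its lowest point is at a large fixed height. Lower it until it first touches $K$. Since $(y_0,v^+(y_0))\in\Sigma$, its lowest point then has height at least $\alpha'-o(1)$, uniformly in $y_0$. Every contact point $(y,z)$ satisfies
$$\alpha'-o(1)+\Lambda|y-y_0|^2/2\le z\le\Phi(y).$$
Fix $\Lambda$ so large that this forces $y$ into a fixed compact subset of $Q$. For large $k$, the Euclidean $r$-neighborhood of the contact set then lies in $D_k\cap\{z>(\alpha+\alpha')/2\}$.

The centers of these balls lie in $\{\rho=R_k\}$ and project onto $r_kE$. Covering them takes at least $|E|r_k^n/|B_1^n|$ unit balls. By Lemma 9,
$$\mathcal H^n\big(\Gamma\cap D_k\cap\{z>(\alpha+\alpha')/2\}\big)\ge a_0|E|\,r_k^n. \tag{15}$$

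*Contacts from below.* In the same way, raise balls of radius $R_k$ inside $K$, with axes over $E$, until they touch $\Gamma$. For large $\Lambda$ and $k$, the contact points lie in $D_k\cap\{z<(\alpha+\alpha')/2\}$.

At a contact point, the principal curvatures of $K$ satisfy $\kappa_i\le1/R_k$, and $\sum\kappa_i\ge0$ by (6). The map $p\mapsto p-R_k\nu(p)$ sends the contact set onto the set of centers. By the arithmetic–geometric mean inequality, its Jacobian there satisfies
$$0\le\prod_{i=1}^n(1-R_k\kappa_i)\le1 .$$
The centers project onto $r_kE$, so the area formula gives
$$\mathcal H^n\big(\Gamma\cap D_k\cap\{z<(\alpha+\alpha')/2\}\big)\ge|E|\,r_k^n. \tag{16}$$
Inequalities (14)–(16) contradict the choice of $Q$.

**Step 4.** By Steps 2 and 3 and the mean value inequalities,
$$v^+(y)\le\frac1{|B_1^n|}\int_{B_1(y)}v^+=\frac1{|B_1^n|}\int_{B_1(y)}v^-\le v^-(y)$$
for every $y$. So $\Sigma$ is the graph of a harmonic function. This function vanishes at $0$ and grows at most like $|y|^{3/2}$. It therefore equals $\xi\cdot y$ for some $\xi\in\mathbb R^n$.

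Consequently, in $B_{r_k}$ the surface $\Gamma$ lies within $o(\omega_k)$ of the hyperplane $x_N=\varepsilon_k\xi\cdot x'$, with $\Omega$ above and $K$ below. This says $\omega_k=o(\omega_k)$, a contradiction. ∎

**Proof of Theorem 1.** By Propositions 11 and 12, $\Omega$ is a half-space. Letting $R\to\infty$ in (9) gives $d\ge\rho$. Lemma 7 gives $d\le\rho$. Hence $u=w(\rho)$. ∎

**Proof of Corollary 2.** (a) Since $f(0)\ge0$, Hopf's lemma gives $c>0$. If $M<\mu$, then (A) gives $f(s)\ge\delta s$ on $(0,M]$ for some $\delta>0$. Thus $-\Delta u\ge\delta u>0$ in $\Omega$. This is impossible, because $\Omega$ contains balls whose first Dirichlet eigenvalue is less than $\delta$. So $M\ge\mu$ and $f(M)\le0$.

(b) Here $c>0$ and $W>0$ on $[0,\mu)$. Lemma 5 gives $M=\mu$, so $f(M)=0$.

In both cases Theorem 1 applies. ∎

## 6. The exterior of a parabola

We prove Theorem 3. It suffices to treat $N=2$ and then add dummy variables. Use coordinates $(x,y)$, so that $\Omega=\{x^2+2y>0\}$. The formula below is a Helmholtz analogue of the classical confocal formula for the potential of an ellipsoid. For the equation $\Delta u=1$, compare [Sa].

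**The solution.** For $s\ge0$ put
$$q(s)=\frac{x^2}{1+s}+2y-s,\qquad D(s)=\sqrt{1+s}.$$
With $\nabla$ and $\Delta$ acting on $(x,y)$,
$$|\nabla q|^2=-4q_s,\qquad\Delta q=4D'/D .$$
For $(x,y)\in\overline\Omega$, the function $q$ has a unique zero $\lambda\ge0$. It is smooth in $(x,y)$ and vanishes exactly on $\Gamma$. At $s=\lambda$ we have $\nabla q\cdot\nabla\lambda=-|\nabla q|^2/q_s=4$.

Define
$$G(s,q)=\sum_{j\ge0}\frac{(-s/4)^jq^{j+1}}{j!\,(j+1)!},\qquad u=\frac14\int_0^\lambda\frac{G(s,q(s))}{D(s)}\,ds .$$
Then $4G_{qs}=-G$, $G(s,0)=0$, and $G_q(s,0)=G_q(0,q)=1$. In particular,
$$\nabla u=\frac14\int_0^\lambda\frac{G_q\nabla q}D\,ds,$$
so both $u$ and $\nabla u$ vanish on $\Gamma$. Furthermore,
$$\frac{G_{qq}|\nabla q|^2+G_q\Delta q}D=-4\frac d{ds}\Big(\frac{G_q(s,q(s))}{D(s)}\Big)-\frac GD .$$
Hence
$$\Delta u=\frac1{D(\lambda)}-\Big(\frac1{D(\lambda)}-1\Big)-u=1-u .$$
It remains to prove $0<u<2$ in $\Omega$.

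**A sine representation.** Fix $(x,y)\in\Omega$. With $r=\sqrt{sq}$, the integral formula for the Bessel function $J_1$ gives
$$G=\frac2s\,rJ_1(r)=\frac4{\pi s}\int_0^r\frac{t\sin t}{\sqrt{r^2-t^2}}\,dt .$$
Let $t_*^2=\max_{[0,\lambda]}sq(s)$. Then
$$u=\int_0^{t_*}a(t)\sin t\,dt,\qquad a(t)=\frac1\pi\int_{\{s>0:\ \Pi(s)>0\}}\frac{t\,ds}{s\sqrt{\Pi(s)}}, \tag{17}$$
where
$$\Pi(s)=(1+s)(sq(s)-t^2)=-s^3+(2y-1)s^2+(x^2+2y-t^2)s-t^2 .$$
The bound $a<1$ proved below justifies the use of Fubini's theorem.

For $0<t<t_*$, the cubic $\Pi$ is negative at $0$ and at $\lambda$, and positive somewhere between. Thus
$$\Pi(s)=(s-s_-)(s_+-s)(s+\sigma),\qquad0<s_-<s_+<\lambda,\quad\sigma>0,$$
with
$$s_-s_+\sigma=t^2,\qquad s_-+s_+=2y-1+\sigma .$$
Since $\Pi(-1)=-x^2\le0$, we have $\sigma\ge1$. Differentiating $\Pi(-\sigma)=0$ with respect to $t$ gives
$$\sigma'(t)=-\frac{2t(\sigma-1)}{(\sigma+s_-)(\sigma+s_+)}\le0 .$$

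Substitute $z=\sigma/s$ in (17), and put $z_1=\sigma/s_+$, $z_2=\sigma/s_-$. We obtain
$$a(t)=\frac1\pi\int_{z_1}^{z_2}\sqrt{\frac z{1+z}}\,\frac{dz}{\sqrt{(z-z_1)(z_2-z)}}\in(0,1).$$

**The function $a$ is strictly decreasing.** For $0\le\alpha<\beta$ and $\xi>0$,
$$\frac1\pi\int_\alpha^\beta\frac{dz}{(z+\xi)\sqrt{(z-\alpha)(\beta-z)}}=\frac1{\sqrt{(\alpha+\xi)(\beta+\xi)}} .$$
The case $[\alpha,\beta]=[0,1]$ yields
$$1-\sqrt{\frac z{1+z}}=\frac1\pi\int_0^1\sqrt{\frac\xi{1-\xi}}\,\frac{d\xi}{z+\xi}.$$
The case $[\alpha,\beta]=[z_1,z_2]$ then gives
$$1-a(t)=\frac1\pi\int_0^1\sqrt{\frac\xi{1-\xi}}\,\frac{d\xi}{\sqrt{\xi^2+(z_1+z_2)\xi+z_1z_2}} .$$
The quantities
$$z_1z_2=\frac{\sigma^3}{t^2},\qquad z_1+z_2=\frac{\sigma^2(2y-1+\sigma)}{t^2}$$
are positive and strictly decreasing in $t$. Hence $a$ is continuous and strictly decreasing on $(0,t_*)$.

Finally, write $\{t:a(t)>h\}=(0,\tau(h))$ for $0<h<1$. By (17),
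$$u=\int_0^1\big(1-\cos\tau(h)\big)\,dh .$$
The function $\tau$ is strictly decreasing on the range of $a$, which is a nondegenerate interval. Therefore $0<u<2$. ∎
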